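\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\uu}{\mathsf u}
\newcommand{\mm}{\mathsf m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Prandtl system beyond Gevrey class 2:\\
generic non-existence and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Prandtl system is known to be locally solvable for data of Gevrey class $2$ in the
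horizontal variable. We prove that this exponent is sharp for the nonlinear system. Under the
structural assumptions of G\'erard-Varet and Masmoudi, and for every $m>2$, a generic small
Gevrey $m$ perturbation of any datum has no $C^5$ solution on any time interval. Under the same
assumptions, uniqueness holds among all solutions bounded in $C^5$, with no Gevrey regularity.
Without any global assumption, one non-degenerate critical point is enough for generic
non-existence in $C^\infty$. The proof combines an indefinite energy with a Carleman estimate.
\end{abstract}

\section{Introduction}

This paper is about the exact range of Gevrey classes in which the Prandtl system can be solved.
The system governs the thin layer in which a slightly viscous flow adjusts to a no-slip wall.
In $\Omega:=\T\times[0,\infty)$, with $\T=\R/2\pi\mathbb Z$, it reads
\begin{equation}\label{P}
\left\{\begin{aligned}
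&\pa_t u+u\pa_xu+v\pa_yu-\pa_y^2u=-\pa_xP,\\
&\pa_xu+\pa_yv=0,\\
&u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to+\infty}u=U,
\end{aligned}\right.
\end{equation}
with $u|_{t=0}=u_0$. Here $U(t,x)$ and $P(t,x)$ are the given traces of the outer Euler flow.
Since $v=-\int_0^y\pa_xu$, the term $v\pa_yu$ costs one derivative in $x$. Two kinds of
hypotheses are known to compensate for this loss.
\begin{itemize}
\item For data that are \emph{monotonic in $y$}, finite regularity is enough. This is due to
Oleinik \cite{OS}. Proofs by energy methods are in \cite{AWXY,MW}, and monotonic data with
degenerate critical points are treated in \cite{ZW}.
\item Otherwise one asks for \emph{high regularity in $x$}. After the analytic theory of
\cite{SC}, G\'erard-Varet and Masmoudi \cite{GM} obtained existence and uniqueness in Gevrey
class $7/4$, for data with a curve of non-degenerate critical points, and asked for the critical
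exponent. Li and Yang \cite{LY} reached class $2$ near a shear flow. Dietert and
G\'erard-Varet \cite{DG} then reached class $2$ with no structural assumption; see \cite{LMY}
for three dimensions.
\end{itemize}

The exponent $2$ is often called optimal, but the evidence is linear. G\'erard-Varet and
Dormy \cite{GD} showed that the linearization at a shear flow with a non-degenerate critical
point has approximate solutions of frequency $k$ that grow like $e^{c\sqrt k\,t}$. The mechanism
had been found formally in \cite{CHT}. Non-existence for linearized equations was proved for
$C^\infty$ data in \cite{GN}. De Anna and Kortum \cite{DK2} recently proved it for Gevrey $4$
data, around time-dependent shear flows that are initially quadratic near the critical point.
For the nonlinear system, it is known that a Sobolev flow map cannot be Lipschitz
\cite{GuN,GN}. None of these results prevents \eqref{P} from having a solution for every smooth
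datum. Also, to our knowledge, uniqueness in the presence of non-degenerate critical points was
known only for analytic or Gevrey solutions.

\emph{We show that, in the setting of \cite{GM}, existence fails in every Gevrey class $m>2$,
while uniqueness requires only five derivatives.} Together with \cite{DG}, this identifies $2$
as the critical exponent of the nonlinear problem. The situation resembles that of nonlinear
elliptic Cauchy problems, for which we refer to M\'etivier \cite{Me}.

\section{Statements of the results}

The pressure is fixed throughout, and the condition at $y=+\infty$ will never be used. We write
$\om:=\pa_yu$ and $\pa^\alpha=\pa_x^{\alpha_1}\pa_y^{\alpha_2}$, and we often denote derivatives
by subscripts. A \emph{classical solution} on $[0,T]$ is a solution of \eqref{P} such that
$\pa_tu$ and the $\pa^\alpha u$, $|\alpha|\le5$, are continuous on $[0,T]\times\Omega$, and
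$$\|u\|_{5,T}:=\max_{|\alpha|\le5}\ \sup_{[0,T]\times\Omega}|\pa^\alpha u|<\infty .$$
As in \cite{GM}, $G^m_\tau(\T)$ is the Banach space with norm
$\sup_j\tau^j(j!)^{-m}(j+1)^{10}\|f^{(j)}\|_{L^2}$.

We consider data $u_0$ with five bounded continuous derivatives, whose vorticity $\om_0$
satisfies the following assumptions. They are those of \cite{GM}, slightly relaxed.

\medskip\noindent
(H) \emph{The zero set of $\om_0$ in $\Omega$ is the union of $J\ge1$ continuous graphs
$y=a_{0,i}(x)$, with $0<a_{0,1}<\dots<a_{0,J}$, on which $\pa_y\om_0\ne0$.}

\medskip\noindent
(H') \emph{There are $\sigma\ge1$ and $\delta,y_*>0$ such that, for $y\ge y_*$ and $|\alpha|\le2$,}
$$|\om_0|\ge\delta(1+y)^{-\sigma},\qquad
|\pa^\alpha\om_0|\le\delta^{-1}(1+y)^{-\sigma-\alpha_2}.$$

Given such a datum, let $\varphi\in C_c^\infty(0,\infty)$ equal $1$ on an open interval that
contains the ranges of all the $a_{0,i}$. Since $\om_0$ does not vanish on
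$\T\times\operatorname{supp}\varphi'$, there is $\eta>0$ such that, for $\|f\|_{L^\infty}<\eta$,
$$u_0^f(x,y):=u_0(x,y)+f(x)\varphi(y)$$
satisfies (H) and (H') with the same critical curves. Let $\cA$ be the set of $f\in C^5(\T)$
with $\|f\|_{L^\infty}<\eta$ for which \eqref{P} has a classical solution with datum $u_0^f$ on
$[0,T]$, for some $T>0$. Our main result says that $\cA$ is very small.

\begin{theorem}[Non-existence beyond Gevrey 2]\label{th1}
Let $u_0$ satisfy {\rm(H)} and {\rm(H')}.
\begin{itemize}
\item[(i)] For all $m>2$ and $\tau>0$, the set $\cA\cap G^m_\tau(\T)$ is meagre in $G^m_\tau(\T)$.
\item[(ii)] Let $\delta_k>0$, $k\ge1$, satisfy $\sum\delta_k<\eta$, $\sum k^5\delta_k<\infty$ and
$k^{-1/2}\log\delta_k\to0$. Then $\sum_{k\ge1}\pm\,\delta_k\cos kx$ belongs to $\cA$ for at most
countably many choices of signs.
\end{itemize}
\end{theorem}

Taking $\delta_k=c\exp(-\sqrt k/\log(k+1))$ in (ii) gives perturbations that lie in all the
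classes $m>2$ at once and admit no solution. The perturbations vanish near the wall and at
infinity, so compatibility conditions play no role in the obstruction.

The solutions in \cite[Theorem 1]{GM} are smooth in $x$ and $H^9$ in $y$, hence classical. If
$u_0$ satisfies the hypotheses of that theorem with $m$ in place of $7/4$, and $\varphi$ is
supported in $(0,3)$, then so does $u_0^f$ for small $f\in G^m_{\tau_0}(\T)$, where $\tau_0$ is
the radius of $u_0$. So for every $m>2$ the existence statement of that theorem fails on a dense
set of data. Its uniqueness statement, on the other hand, extends far beyond Gevrey classes. Set
$$\|w\|_{(\kappa)}^2:=\int_\Omega e^{-\kappa y}(w^2+w_y^2).$$

\begin{theorem}[Uniqueness and conditional stability]\label{th2}
Let $u,\tilde u$ be classical solutions on $[0,T_0]$ with
$\|u\|_{5,T_0},\|\tilde u\|_{5,T_0}\le M$. Assume that $u(0)$ satisfies {\rm(H)} and {\rm(H')}.
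There are $T',C>0$, depending only on $u$ and $M$, such that
$$\int_0^{T'}\|\tilde u(t)-u(t)\|_{(2)}^2\,dt\le C\,\|\tilde u(0)-u(0)\|_{(1)}^{2/3}.$$
In particular, if $\tilde u(0)=u(0)$ then $\tilde u=u$ on $[0,T']$. If moreover $u(t)$
satisfies {\rm(H)} and {\rm(H')} for each $t<T_0$, then $\tilde u=u$ on $[0,T_0]$.
\end{theorem}

For smooth data the obstruction is local, and no global structure is needed. A \emph{local
solution} at $(x_0,y_0)$ is a pair $(u,v)$ that solves the first two equations of \eqref{P} on
$[0,r]\times\overline B((x_0,y_0),r)$ for some $r>0$, with $\pa_tu$, $\pa^\alpha u$
($|\alpha|\le5$) and $\pa^\alpha v$ ($|\alpha|\le4$) continuous.

\begin{theorem}[Local non-existence]\label{th3}
Let $u_0$ be $C^5$ near $(x_0,y_0)$, with $\pa_yu_0=0$ and $\pa_y^2u_0\neq0$ at this point.
For all $f$ outside a meagre subset of $C^\infty(\T)$, there is no local solution at $(x_0,y_0)$
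with initial value $u_0(x,y)+f(x)$.
\end{theorem}

Let us describe the proof. In \cite{GM}, the loss of derivative is handled by two positive
energies. One is used near the critical curve and comes from the hydrostatic Euler equations
\cite{Br,MWh}. The other is used away from the curve and comes from the monotonic theory
\cite{MW}. Cutting off the first one creates an error that still loses a derivative. We observe
that, in suitable variables $(\xi,Y)$ in which the curve is $\{Y=0\}$, this error is cancelled
exactly by one extra term:
\begin{equation}\label{Q}
Q:=\iint\Big(\chi(Y)\,W_Y^2+\frac{\chi'(Y)}{Y}\,W^2\Big)\,d\xi\,dY .
\end{equation}
Here $\chi$ is a cutoff and $W$ is essentially the difference of two solutions. The price is
that $Q$ is not positive. However, at each frequency $k$ it becomes positive once a single
Gaussian average of $W$ is controlled. This average is the amplitude of the unstable mode of
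\cite{CHT,GD}; see \cite{DK1} for the link between this mode and the harmonic oscillator. The
amplitude approximately solves the scalar equation $\pa_tZ=\nu(1+\pa_\xi)^{1/2}Z$, with $\nu>0$.
We estimate it with a Carleman weight, following Calder\'on's method \cite{Ca}.

One outcome is a constraint on the data. If $u_0^f$ and $u_0^{f+g}$ both have solutions, then
\begin{equation}\label{key}
\|g\|_{H^{1/8}}\le C\,\|g\|_{L^2}\,\log^{1/4}\big(2+\|g\|_{L^2}^{-1}\big),
\end{equation}
where $C$ depends on the second solution only through its lifespan and its bound. For
$g=\delta\cos kx$ with $k$ large, this forces $\delta\le e^{-c\sqrt k}$, which is the Gevrey $2$
rate.

\section{A priori estimates}

Let $u,\tilde u$ be as in Theorem \ref{th2}. The differences $w:=\tilde u-u$ and
$q:=\tilde v-v$ satisfy
\begin{equation}\label{w}
\tilde Lw+\tilde u_xw+\om q=0,\qquad q_y=-w_x,\qquad
\tilde L:=\pa_t+u\pa_x+\tilde v\pa_y-\pa_y^2 .
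\end{equation}
For $0<T\le1$ and $\lambda\ge1/T$ we use the weight $\Phi(t):=\lambda(2t-t^2/(2T))$. On $[0,T]$,
$$\lambda\le\Phi'\le2\lambda,\qquad \Phi''=-\lambda/T,\qquad \Phi(0)=0,\qquad
2\Phi(T)=3\lambda T .$$

\begin{theorem}[Main a priori estimate]\label{th4}
There are $T_*,C>0$, depending only on $u$ and $M$, such that for $T\le T_*$ and $\lambda\ge1/T$,
\begin{multline}\label{main}
T\sum_{i=1}^J\big\|w(0,\cdot,a_{0,i}(\cdot))\big\|^2_{H^{1/8}(\T)}
+\lambda^{-1/2}\int_0^Te^{-2\Phi}\|w(t)\|_{(2)}^2\,dt\\
\le C\big(\lambda^{1/2}\|w(0)\|_{(1)}^2+e^{-3\lambda T}\big).
\end{multline}
\end{theorem}

In this section the constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, never depend
on $\lambda$, $T$ or the frequency $k$. They depend on $\tilde u$ only through $M$.

\subsection{Preliminaries}

The two lemmas of this paragraph are proved in the appendix.

\begin{lemma}\label{persist}
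There is $T_1>0$ such that, for $t\le T_1$, $u(t)$ satisfies {\rm(H)} with curves $y=a_i(t,x)$,
and satisfies {\rm(H')} with constants independent of $t$. The $a_i$ are $C^1$ and have four
continuous derivatives in $x$.
\end{lemma}

For a $C^2$ function $W$ of a variable $Y$ in an interval centred at $0$, we set
$$W^0:=W(0),\qquad W^*(Y):=\max_{|Y'|\le|Y|}\big(|W(Y')|+|W_Y(Y')|\big),$$
$$G:=\frac{W-W^0}{Y},\qquad B:=W_Y-G,\qquad
e_\lambda[W]:=(W^0)^2+\int_{-d}^d\big(B^2+\lambda^{-1}W_{YY}^2\big)dY,$$
where $0<d\le1$ is a fixed width.

\begin{lemma}\label{interp}
For $\lambda\ge1$, one has $\ W^*(d)^2\lesssim\lambda^{1/2}e_\lambda[W]+\min_{|Y|\le d}G(Y)^2$.
\end{lemma}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(\T)$,
and $s(D)$ for the Fourier multiplier with symbol $s(k)$. The commutator of $s(D)$ with a
function $a$ has Fourier kernel $(s(k)-s(l))\hat a(k-l)$. By Young's inequality,
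\begin{equation}\label{comm}
\|[s(D),a]\|_{L^2\to L^2}\le \operatorname{Lip}(s)\sum_j|j||\hat a(j)|
\lesssim \operatorname{Lip}(s)\,\|a\|_{C^2}.
\end{equation}

\subsection{Normal form near a critical curve}\label{secnf}

Let $a$ be one of the $a_i$, and let $\pm$ be the sign of $\om_y$ on it. Set
$u^c(t,x):=u(t,x,a(t,x))$. Define $X(t,\xi)$ and $\nu(t,\xi)$ by
$$X_t=u^c(t,X),\qquad X(0,\xi)=\pm\xi,\qquad
\nu:=\Big(\frac{\om_y(t,X,a(t,X))}{2X_\xi}\Big)^{1/2}.$$
We use the coordinates $(\xi,Y)\in\Sigma:=\T\times[-2d,2d]$ given by
$$x=X(t,\xi),\qquad y=a(t,x)+\nu^{-1/2}Y,$$
and we set
$$\uu:=\frac{u-u^c}{X_\xi},\qquad
n:=\frac{\uu_Y}{Y}=\frac1{\nu X_\xi}\int_0^1\om_y(t,X,a+s\nu^{-1/2}Y)\,ds .$$
By the vorticity equation, $\om_y$ and $\om_{yy}$ are $C^1$ in $(t,x,y)$. Hence
\begin{equation}\label{coef}
\nu>0,\qquad \nu,\,n,\,n_Y\in C^1,\qquad \nu_{\xi\xi}\in C^0,\qquad n|_{Y=0}=2\nu,\qquad
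\uu=\int_0^YY'n\,dY'.
\end{equation}
We take $d$ so small that $n>0$ on $[0,T_1]\times\Sigma$, and that the closed strips attached to
the $J$ curves meet neither each other nor the wall.

Let $\underline w$ be $w$ in the new coordinates. Then $w_{yy}=\nu\underline w_{YY}$ and
$$\underline w_t=w_t+u^cw_x+O(|\underline w_Y|),\qquad
\underline w_\xi=X_\xi w_x+O(|\underline w_Y|),$$
$$\om=\nu^{1/2}X_\xi\,Yn,\qquad
q=q|_{Y=0}-\nu^{-1/2}X_\xi^{-1}\int_0^Y\underline w_\xi+O(\underline w^*).$$
As $\tilde v$ and $\tilde u_x$ are bounded on the strip, \eqref{w} becomes
$$\underline w_t+\uu\,\underline w_\xi-Yn\int_0^Y\underline w_\xi-\nu\underline w_{YY}
=Yn\,h+O(\underline w^*),\qquad h:=-\nu^{1/2}X_\xi\,q|_{Y=0}.$$
Now put $W:=\underline w/n$ and divide by $n$. The functions $W$ and $W_Y$ are $C^1$, and
\begin{equation}\label{nf}
W_t+\cT W-\nu W_{YY}=Yh(t,\xi)+F,\qquad \cT W:=\uu W_\xi-Y\int_0^YnW_\xi ,
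\end{equation}
with
\begin{equation}\label{Fb}
|F|\lesssim W^* .
\end{equation}
No bound on $h$ will be needed. The next proposition does not assume \eqref{Fb}. We write
$|W|_\Sigma^2:=\int_\Sigma(W^2+W_Y^2)$.

\begin{proposition}[Estimate near a critical curve]\label{inner}
Assume \eqref{coef} on $[0,T_1]\times\Sigma$. There is $T_*>0$ with the following property.
Let $T\le T_*$ and $\lambda\ge1/T$. Let $W$ solve \eqref{nf}, with $W,W_Y\in C^1$ and $h,F$
continuous. Then
$$T\|W^0(0)\|_{H^{1/8}}^2+\int_0^T\!\!\int_\T e^{-2\Phi}e_\lambda[W]\ \lesssim\ \cR,$$
where
\begin{multline*}
\cR:=\lambda^{1/2}|W(0)|_\Sigma^2+e^{-3\lambda T}\big(|W(T)|_\Sigma^2+|W_\xi(T)|_\Sigma^2\big)\\
+\int_0^T\!\!\int_\Sigma e^{-2\Phi}\Big(\frac1\lambda+\frac T{1+\lambda Y^2}\Big)
\big(F^2+(W^*)^2\big).
\end{multline*}
The time $T_*$ and the implicit constant depend only on $d$, $\nu$ and $n$.
\end{proposition}

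The proof occupies the next two paragraphs.

\subsection{Estimate of the indefinite energy}

Let $\chi\in C_c^\infty(-2d,2d)$ be even, nonincreasing in $|Y|$, equal to $1$ on $[-d,d]$, and
such that $|\chi'|\lesssim\chi^{1/2}$. Define $Q(t)$ by \eqref{Q}. Clearly
$|Q|\lesssim|W|_\Sigma^2$.

\begin{lemma}\label{energy}
One has $\ Q'+c\int_\Sigma\chi W_{YY}^2\le C\int_\Sigma\big(F^2+(W^*)^2\big)$.
\end{lemma}

\begin{proof}
We have $Q'=2\int_\Sigma W_t\,\cG W$, where $\cG W:=-(\chi W_Y)_Y+\chi'W/Y$. The operator $\cG$ is
symmetric and $\cG Y=0$. So the term $Yh$ in \eqref{nf} does not contribute.

Let $I:=\int_0^YnW_\xi$. Since $\uu_Y=Yn$, we have $(\cT W)_Y=\uu W_{\xi Y}-I$. Therefore
\begin{align*}
\int_\Sigma\cT W\,\cG W
&=\int_\Sigma\Big(\chi\uu W_YW_{\xi Y}+\frac{\chi'}Y\uu WW_\xi-(\chi W)_Y\,I\Big)\\
&=\int_\Sigma\Big(\chi\uu W_YW_{\xi Y}+\Big(\frac{\chi'}Y\uu+\chi n\Big)WW_\xi\Big).
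\end{align*}
After integration by parts in $\xi$, this is $O(|W|_\Sigma^2)$: no derivative is lost.

Finally, $\cG W=-\chi W_{YY}+\chi'(W/Y-W_Y)$, so Young's inequality gives
$$\int_\Sigma(\nu W_{YY}+F)\,\cG W\le-\frac12\int_\Sigma\nu\chi W_{YY}^2
+C\int_\Sigma F^2+C|W|_\Sigma^2 .$$
The lemma follows.
\end{proof}

We now identify the negative direction of $Q$. For $k\in\R$, let
$$\mu(k):=\sqrt{1+ik}=\mu_1+i\mu_2,\qquad E_k(Y):=e^{-\mu Y^2/2},\qquad
\psi_k:=-\frac{(\chi E_k)'}{Y}=\Big(\mu\chi-\frac{\chi'}Y\Big)E_k,$$
with the principal square root. The function $\psi_k$ is even. One has $\mu_1\ge1$,
$|\mu_2|\le\mu_1$, $|\pa_k\mu|=1/(2|\mu|)$, and
\begin{equation}\label{psi}
|E_k|\le e^{-|\mu|Y^2/3},\qquad|\psi_k|\lesssim|\mu|\,e^{-|\mu|Y^2/3}.
\end{equation}
With hats denoting Fourier coefficients in $\xi$, the \emph{unstable amplitude} $z(t,\xi)$ is
defined by
$$\hat z(k):=|\mu|^{-1/4}\int\psi_k(Y)\,\hat W(k,Y)\,dY .$$

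\begin{lemma}\label{coerc}
For some $C_1>0$, one has $\ \|W^0\|_{H^{1/8}}^2+\int_\Sigma\chi B^2\lesssim Q+C_1\|z\|^2$.
\end{lemma}

\begin{proof}
By Plancherel's theorem we may fix $k$. We write $W(Y)$ for $\hat W(k,Y)$ and $E$ for $E_k$, and
we put $\zeta:=\int\psi_kW$ and $R:=W-W^0\overline E$. Since $R(0)=0$, we have
$\int\chi|R|^2/Y^2=\int(\chi|R|^2)'/Y$. Expanding $|R|^2$ gives
$$(\chi|R|^2)'-2\chi\Re(\overline{W'}R)
=\chi'|W|^2-2\Re\big(\overline{W^0}(\chi E)'W\big)+|W^0|^2(\chi|E|^2)' .$$
Divide by $Y$, add $\chi|W'|^2$ and integrate. This yields the identity
\begin{equation}\label{id}
\int\Big(\chi|W'|^2+\frac{\chi'}Y|W|^2\Big)
=\int\chi\Big|W'-\frac RY\Big|^2+N_k|W^0|^2-2\Re\big(\overline{W^0}\zeta\big),
\end{equation}
where
$$N_k:=-\int\frac{(\chi|E|^2)'}{Y}\ \ge\ \int_{-d}^d2\mu_1e^{-\mu_1Y^2}dY\ \gtrsim\ |\mu|^{1/2}.$$
The last term of \eqref{id} is at most $\frac12N_k|W^0|^2+C|\mu|^{-1/2}|\zeta|^2$ in modulus.
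Moreover $W'-R/Y=B-W^0(1-\overline E)/Y$. As $|1-E|\le\min(2,|\mu|Y^2)$, we have
$\int|1-E|^2/Y^2\lesssim|\mu|^{1/2}$, and so
$$\int\chi|B|^2\lesssim\int\chi|W'-R/Y|^2+|\mu|^{1/2}|W^0|^2 .$$
Since $|\mu|^{1/2}=(1+k^2)^{1/8}$, summing over $k$ proves the lemma.
\end{proof}

\subsection{Estimate of the unstable amplitude}

Let $Z:=(\lambda+|\mu(D)|)^{-1/2}z$, that is,
$$\hat Z(k)=\mm(k)\int\psi_k\hat W\,dY,\qquad \mm:=|\mu|^{-1/4}(\lambda+|\mu|)^{-1/2}.$$
By \eqref{psi}, $\mm\|\psi_k\|_{L^2}\lesssim1$. Hence
$Z\in C^1([0,T];L^2)\cap C([0,T];H^1)$, which justifies the computations below.

\begin{lemma}\label{ampl}
One has $\displaystyle\ \|Z_t-\nu\mu(D)Z\|^2\lesssim
\int_\Sigma\frac{F^2+(W^*)^2}{1+\lambda Y^2}$.
\end{lemma}

\begin{proof}
\emph{Reduction to the quadratic profile.} We have $\cT W=\pa_\xi(\uu W-Y\int_0^YnW)+O(W^*)$.
With $n_1:=n_Y|_{Y=0}$, Taylor's formula gives
$$n=2\nu+n_1Y+O(Y^2),\qquad \uu=\nu Y^2+\tfrac13n_1Y^3+O(Y^4),\qquad W=W^0+O(|Y|W^*).$$
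Set $\cK V:=Y^2V-2Y\int_0^YV$ and $h_1:=-n_1W^0/6$. Then
$$\uu W-Y\int_0^YnW=\cK(\nu W)+Y^3h_1+Y^4F_1,\qquad |F_1|\lesssim W^*.$$
We add $\cK(\nu W)=O(W^*)$ to both sides of \eqref{nf} and take Fourier coefficients:
\begin{equation}\label{four}
\pa_t\hat W+(\mu^2\cK-\pa_Y^2)\widehat{\nu W}
=Y\hat h-ikY^3\hat h_1+\hat F_0-ikY^4\hat F_1,\qquad |F_0|\lesssim|F|+W^*.
\end{equation}

\emph{Testing against $\psi_k$.} Since $Y\psi_k=-(\chi E_k)'$, for any $V\in C^2$ we have
$$\int\psi_k(\mu^2\cK-\pa_Y^2)V=\int\big(\mu^2Y^2\psi_k-2\mu^2\chi E_k-\psi_k''\big)V
=:\int(-\mu\psi_k+r_k)V .$$
On $[-d,d]$ we have $\psi_k=\mu E_k$ and $E_k''=(\mu^2Y^2-\mu)E_k$, so $r_k=0$ there. Elsewhere
$|r_k|\lesssim|\mu|^3|E_k|$. The terms with $\hat h$ and $\hat h_1$ in \eqref{four} are odd in $Y$
and drop out. Thus
\begin{equation}\label{Zeq}
\pa_t\hat Z-\mm\mu\int\psi_k\widehat{\nu W}
=\mm\int\big(\psi_k\hat F_0-ikY^4\psi_k\hat F_1-r_k\widehat{\nu W}\big).
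\end{equation}
By \eqref{psi} and $|k|\le|\mu|^2$, the three kernels $\psi_k$, $kY^4\psi_k$ and $r_k$ are
$O(|\mu|e^{-|\mu|Y^2/4})$. For any function $V(Y)$, the Cauchy--Schwarz inequality gives
$$\mm^2\Big(\int|\mu|e^{-|\mu|Y^2/4}|V|\Big)^2
\lesssim\int\frac{|\mu|}{\lambda+|\mu|}\,e^{-|\mu|Y^2/4}|V|^2
\lesssim\int\frac{|V|^2}{1+\lambda Y^2},$$
because $\frac{|\mu|}{\lambda+|\mu|}(1+\lambda Y^2)\le1+|\mu|Y^2$. After summation over $k$, the
right-hand side of \eqref{Zeq} satisfies the required bound.

\emph{Commuting with $\nu$.} Let $s_Y(k):=\mm\mu\psi_k(Y)$. We have
$|\pa_kE_k|\lesssim|\mu|^{-2}$, hence $|\pa_k(\mu\psi_k)|\lesssim1$. Also
$|\mu\psi_k|\lesssim|\mu|^2$, $|\pa_k\mm|\lesssim\mm|\mu|^{-2}$ and $\mm\le\lambda^{-1/2}$. So
$\operatorname{Lip}(s_Y)\lesssim\lambda^{-1/2}$, uniformly in $Y$. By \eqref{comm},
$$\Big\|\int s_Y(D)(\nu W)\,dY-\nu\mu(D)Z\Big\|^2=\Big\|\int[s_Y(D),\nu]W\,dY\Big\|^2
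\lesssim\frac1\lambda\int_\Sigma W^2 .$$
Since $1+\lambda Y^2\le5\lambda$ on $\Sigma$, this term satisfies the required bound as well.
\end{proof}

\begin{lemma}\label{carl}
If $T_*$ is small enough, then $\ T\|z(0)\|^2+\int_0^Te^{-2\Phi}\|z\|^2dt\lesssim\cR$.
\end{lemma}

\begin{proof}
Let $S:=\sqrt\nu\,\mu_1(D)\sqrt\nu$ and $A:=i\sqrt\nu\,\mu_2(D)\sqrt\nu$. The operator $S$ is
symmetric, $A$ is skew-symmetric, and $\nu\mu(D)-S-A$ is bounded by \eqref{comm}. Applying
\eqref{comm} to $\mu_1^{1/2}$, and using $\|z\|^2=\lambda\|Z\|^2+\||\mu(D)|^{1/2}Z\|^2$, we get
\begin{equation}\label{equiv}
\|z\|^2\lesssim\langle SZ,Z\rangle+\lambda\|Z\|^2\lesssim\|z\|^2 .
\end{equation}
Put $V:=e^{-\Phi}Z$ and $H:=(\Phi'-S)V$. Then $e^{-\Phi}(Z_t-SZ-AZ)=(V_t-AV)+H$, and
\begin{align*}
\|(V_t-AV)+H\|^2&\ge\|H\|^2+2\Re\langle V_t-AV,H\rangle\\
&=\|H\|^2+\frac d{dt}\langle H,V\rangle+\frac\lambda T\|V\|^2
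+\langle S_tV,V\rangle+2\Re\langle AV,SV\rangle .
\end{align*}
We bound the last two terms. First,
$\langle S_tV,V\rangle=\Re\langle SV,\nu^{-1}\nu_tV\rangle$. Next, by \eqref{comm},
$$SV=\mu_1(D)(\nu V)+O(\|V\|),\qquad AV=i\mu_2(D)(\nu V)+O(\|V\|)\qquad\text{in }L^2.$$
The scalar product of the two leading terms is purely imaginary, and $|\mu_2|\le\mu_1$.
Since $\|SV\|\le\|H\|+2\lambda\|V\|$, it follows that
$$|\langle S_tV,V\rangle|+2|\Re\langle AV,SV\rangle|
\le C(\|SV\|+\|V\|)\|V\|\le\tfrac12\|H\|^2+C\lambda\|V\|^2 .$$
For small $T_*$ we obtain
$$\frac d{dt}\langle H,V\rangle+\frac12\|H\|^2+\frac\lambda{2T}\|V\|^2
\le2e^{-2\Phi}\|Z_t-\nu\mu(D)Z\|^2 .$$
By \eqref{equiv} and $\lambda T\ge1$,
$$e^{-2\Phi}\|z\|^2\lesssim\|H\|\|V\|+\lambda\|V\|^2
\lesssim T\Big(\|H\|^2+\frac\lambda T\|V\|^2\Big).$$
Again by \eqref{equiv}, $-\langle H,V\rangle\ge c\|z\|^2-C\lambda\|Z\|^2$ at $t=0$, and
$-\langle H,V\rangle\le Ce^{-3\lambda T}\|z\|^2$ at $t=T$. Integration in time gives
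\begin{multline}\label{c1}
\|z(0)\|^2+\frac1T\int_0^Te^{-2\Phi}\|z\|^2\\
\lesssim\lambda\|Z(0)\|^2+e^{-3\lambda T}\|z(T)\|^2+\int_0^Te^{-2\Phi}\|Z_t-\nu\mu(D)Z\|^2 .
\end{multline}
Finally $\|\psi_k\|_{L^1}\lesssim|\mu|^{1/2}$, so
$|\hat z(k)|^2\lesssim|\mu|^{1/2}\|\hat W(k,\cdot)\|_{H^1}^2$. As
$\lambda|\mu|^{1/2}/(\lambda+|\mu|)\le\lambda^{1/2}$, we deduce
$$\lambda\|Z\|^2\lesssim\lambda^{1/2}|W|_\Sigma^2,\qquad
\|z\|^2\lesssim|W|_\Sigma^2+|W_\xi|_\Sigma^2 .$$
We insert these bounds and Lemma \ref{ampl} in \eqref{c1}, and multiply by $T\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inner}]
Multiply the inequality of Lemma \ref{energy} by $\lambda^{-1}e^{-2\Phi}$ and integrate by parts
in time. Since $|Q|\lesssim|W|_\Sigma^2$,
$$\int_0^Te^{-2\Phi}\Big(\frac{2\Phi'}\lambda\,Q+\frac c\lambda\int_\Sigma\chi W_{YY}^2\Big)dt
\le C\cR .$$
By Lemma \ref{carl}, the same bound holds with $Q+C_1\|z\|^2$ in place of $Q$.
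Lemma \ref{coerc} and $\Phi'\ge\lambda$ then give the estimate on $e_\lambda[W]$. The same two
lemmas give $T\|W^0(0)\|^2_{H^{1/8}}\lesssim|W(0)|_\Sigma^2+T\|z(0)\|^2\lesssim\cR$.
\end{proof}

\subsection{Estimate of the monotonicity energy}

Away from the critical curves we use the unknown of \cite{AWXY,MW},
$$p:=w_y-bw=\om\,\pa_y(w/\om),\qquad b:=\om_y/\om .$$
Let $\varrho:=\prod_i\varrho_0(y-a_i(t,x))$, where $0\le\varrho_0\le1$ is smooth and vanishes near
$0$. We choose $\varrho_0$ so that $\varrho=1$ outside the $J$ layers $\{|Y|\le d\}$. Set
$$\rho:=\varrho^2e^{-\kappa(t)y},\qquad\kappa(t):=e^{Mt},$$
and take $T_*\le T_1$ so small that $\kappa\le2$.

\begin{proposition}[Estimate away from the critical curves]\label{outer}
One has
$$\int_0^T\!\!\int_\Omega e^{-2\Phi}\rho\,\big(p^2+\lambda^{-1}p_y^2\big)
\lesssim\frac1\lambda\|w(0)\|_{(1)}^2+\frac1\lambda\int_0^Te^{-2\Phi}\|w\|_{(\kappa)}^2\,dt .$$
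\end{proposition}

\begin{proof}
Let $L:=\pa_t+u\pa_x+v\pa_y-\pa_y^2=\tilde L-q\pa_y$. From $L\om=0$ we get $L\log|\om|=b^2$.
Differentiating in $y$ gives $Lb=2bb_y-\om_x+u_xb$. Differentiating \eqref{w} in $y$ gives
$\tilde Lw_y+\tilde u_{xy}w+\om_yq=0$. We substitute these relations in
$\tilde Lp=\tilde Lw_y-b\tilde Lw-(\tilde Lb)w+2b_yw_y$. The terms $\om_yq$ cancel, and
$$\tilde Lp=2b_yp-(w_{xy}-bw_x+qb_y)\,w .$$
By Lemma \ref{persist}, $(1+y)|b|+(1+y)^2|b_y|\lesssim1$ on the support of $\varrho$. Also
$|q|\le2My$. Hence $|p|+|\tilde Lp|\lesssim|w|+|w_y|$ on this support. At $y=0$, equation
\eqref{w} gives $w_{yy}=0$, so that $p_y=-bp$ there.

All the functions involved grow at most polynomially in $y$, so we may integrate by parts:
\begin{multline*}
\frac d{dt}\int_\Omega\rho p^2+2\int_\Omega\rho p_y^2
=\int_\Omega(\rho_t+u\rho_x+\tilde v\rho_y-w_x\rho)\,p^2\\
-2\int_\Omega\rho_ypp_y+2\int_{\{y=0\}}bp^2+2\int_\Omega\rho p\,\tilde Lp .
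\end{multline*}
In the first integral, derivatives of the exponential produce the factor
$-(\kappa'y+\kappa\tilde v)\rho$. It is nonpositive, because $|\tilde v|\le My$. The other
contributions to this integral are $O(\|w\|_{(\kappa)}^2)$, and so is the last integral. For the
two middle terms we use $|\rho_y|\lesssim\varrho e^{-\kappa y}$ and the trace inequality. They
are at most $\int_\Omega\rho p_y^2+C\|w\|_{(\kappa)}^2$. Thus
$$\frac d{dt}\int_\Omega\rho p^2+\int_\Omega\rho p_y^2\le C\|w\|_{(\kappa)}^2 .$$
It remains to multiply by $\lambda^{-1}e^{-2\Phi}$ and integrate in time.
\end{proof}

\subsection{Conclusion: proof of Theorem \ref{th4}}

Let $W_i$ be the unknown attached to the curve $a_i$. For fixed $(t,x)$, set
$$\cE:=\sum_{i=1}^Je_\lambda[W_i]+\int_0^\infty\rho\,(p^2+\lambda^{-1}p_y^2)\,dy,$$
where each $W_i$ is evaluated at the value of $\xi$ that corresponds to $x$. We claim that
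\begin{equation}\label{rec}
\sum_{i=1}^JW_i^*(2d)^2+\int_0^\infty e^{-\kappa y}(w^2+w_y^2)\,dy\lesssim\lambda^{1/2}\cE .
\end{equation}
Fix a height $y_1$ above all the strips. Removing the layers $\{|Y|<d\}$ from $[0,y_1]$ leaves
intervals $I_0,\dots,I_J$ whose lengths are bounded below. On each of them $\rho\gtrsim1$, and so
$$p^2\lesssim\|p\|_{L^2(I_i)}^2+\|p\|_{L^2(I_i)}\|p_y\|_{L^2(I_i)}\lesssim\lambda^{1/2}\cE .$$
Suppose that $w^2\lesssim\lambda^{1/2}\cE$ at the lower end of $I_i$. This is true for $i=0$,
since $w$ vanishes at the wall. Gronwall's lemma applied to $w_y=p+bw$ gives
$w^2+w_y^2\lesssim\lambda^{1/2}\cE$ on $I_i$. If $i<J$, it follows that
$G(-d)^2\lesssim\lambda^{1/2}\cE$ in the next layer. Lemma \ref{interp} then extends the bound on
$w^2+w_y^2$ across that layer, up to the lower end of $I_{i+1}$. By induction, the bound holds on
all of $[0,y_1]$.

For $y\ge y'\ge y_1$, Lemma \ref{persist} gives $|\om(y)|\lesssim|\om(y')|$. Integrating
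$\pa_y(w/\om)=p/\om$, we find $|w(y)|\lesssim|w(y_1)|+\int_{y_1}^y|p|$. Since $\kappa\ge1$,
Young's inequality for convolutions gives
$$\int_{y_1}^\infty e^{-\kappa y}\Big(\int_{y_1}^y|p|\Big)^2dy
\le4\int_{y_1}^\infty e^{-\kappa y}p^2\,dy .$$
Together with $w_y=p+bw$, this proves \eqref{rec}.

We now add Proposition \ref{outer} and Proposition \ref{inner} for each curve. The measures $dx$
and $d\xi$ are comparable. We have $|W_i(0)|_\Sigma\lesssim\|w(0)\|_{(1)}$, and the norms at time
$T$ in $\cR$ are bounded in terms of $u$ and $M$. Moreover,
$$\int_{-2d}^{2d}\Big(\frac1\lambda+\frac T{1+\lambda Y^2}\Big)dY
\lesssim\lambda^{-1}+T\lambda^{-1/2}.$$
Using \eqref{Fb} and \eqref{rec}, we arrive at
\begin{multline*}
T\sum_i\|W_i^0(0)\|_{H^{1/8}}^2+\int_0^T\!\!\int_\T e^{-2\Phi}\cE\\
\lesssim\lambda^{1/2}\|w(0)\|_{(1)}^2+e^{-3\lambda T}
+(\lambda^{-1/2}+T)\int_0^T\!\!\int_\T e^{-2\Phi}\cE .
\end{multline*}
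Since $\lambda^{-1/2}+T\le2\sqrt{T_*}$, the last term is absorbed when $T_*$ is small. At $t=0$,
the trace of $w$ on the $i$-th curve is $2\nu W_i^0$, with $x=\pm\xi$, and multiplication by $\nu$
is bounded on $H^{1/8}$. A last use of \eqref{rec} yields \eqref{main}. \qed

\section{Non-existence}

\subsection{Gevrey data: proof of Theorem \ref{th1}}

Let $\cA_j$ be the set of $f\in\cA$ that admit a solution on $[0,1/j]$ with
$\|u\|_{5,1/j}\le j$. Then $\cA=\bigcup_{j\ge1}\cA_j$. Fix $f\in\cA_j$ and a corresponding
solution $u$. Let $f+g\in\cA_j$, $g\neq0$, with solution $\tilde u$. Then $w(0)=g\varphi$ has trace
$g$ on the critical curves, and $\eps:=\|w(0)\|_{(1)}$ is a fixed multiple of $\|g\|$. We apply
\eqref{main} with
\begin{equation}\label{lam}
T=T_*,\qquad\lambda=T_*^{-1}\max\big(1,\tfrac23\log(1/\eps)\big),
\end{equation}
so that $e^{-3\lambda T}\le\eps^2$. This proves \eqref{key} for all such $g$, with a constant that
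depends on $u$ and $j$ but not on $g$.

\emph{Proof of (i).} Choose $1/m<\theta<1/2$ and let $g_k:=e^{-k^\theta}\cos kx$. Using
$l+1\le2^l$,
$$\|\cos kx\|_{G^m_\tau}\le C\sup_l\frac{(2^{10}\tau k)^l}{(l!)^m}
\le C\exp\big(m(2^{10}\tau k)^{1/m}\big).$$
Hence $g_k\to0$ in $G^m_\tau$. For $g=g_k$, inequality \eqref{key} would give
$k^{1/8}\le Ck^{\theta/4}$, which is false for large $k$. The failure of \eqref{key} is an open
condition on $g\ne0$. So, for large $k$, a whole neighbourhood of $f+g_k$ in $G^m_\tau$ avoids
$\cA_j$. Thus every open subset of $G^m_\tau$ that meets $\cA_j$ contains a nonempty open set
that does not. This means that $\cA_j\cap G^m_\tau$ is nowhere dense.

\emph{Proof of (ii).} Suppose that $f$ and $f+g$ are two of the series in (ii), both in $\cA_j$,
whose signs first differ at the index $k$. Then $\|g\|_{H^{1/8}}\ge k^{1/8}\|g\|$ and
$\|g\|\ge\delta_k$. So \eqref{key} gives $\sqrt k\le C\log(2+1/\delta_k)$, which bounds $k$
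independently of $g$. Hence $f$ is distinguished from all the other series in $\cA_j$ by a finite
initial string of signs. There are only countably many such strings. \qed

\subsection{Local solutions: proof of Theorem \ref{th3}}

By the symmetry $(x,u)\mapsto(-x,-u)$, we may assume $\pa_y^2u_0(x_0,y_0)>0$. Let $\cA_j$ now be
the set of $f\in C^\infty(\T)$ that admit a local solution with $r=1/j$, all the derivatives in
the definition being bounded by $j$. Fix $f\in\cA_j$, with solution $(u,v)$. Let $f+g\in\cA_j$,
with solution $(\tilde u,\tilde v)$. All constants and neighbourhoods below are independent
of $g$.

\emph{Alignment of the critical curves.} The two vorticities coincide at $t=0$. By the vorticity
equation, they and their $y$-derivatives are bounded in $C^1$. So near $(0,x_0,y_0)$ they vanish
on graphs $y=a(t,x)$ and $y=\tilde a(t,x)$, bounded in $C^1$, and $s:=\tilde a-a$ vanishes at
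$t=0$. We use Prandtl's transposition: the pair
$$\check u:=\tilde u(t,x,y+s),\qquad\check v:=\tilde v(t,x,y+s)-s_t-s_x\check u$$
solves the same two equations. Hence $w:=\check u-u$ satisfies \eqref{w}, with
$(\check u,\check v)$ in place of $(\tilde u,\tilde v)$. The functions $w$ and $w_y$ are bounded
in $C^1$, $w|_{t=0}=g(x)$, and $w_y=0$ on $y=a$.

The computation of Section \ref{secnf} is local. It gives \eqref{nf} and \eqref{Fb} for small $t$,
for $|Y|\le2d$ with $d$ small, and for $\xi$ near $x_0$. We extend $\nu$ and $n$ to $\xi\in\T$ by
composing them with a smooth map from $\T$ into this neighbourhood of $x_0$, equal to the
identity on an open interval $I\ni x_0$. This preserves \eqref{coef}. Since $(nW)_Y=0$ at $Y=0$,
we have $|G(0)|=|W_Y(0)|\lesssim|W^0|$. So the last term in Lemma \ref{interp} can be dropped.

\emph{Iteration over nested boxes.} Fix an integer $N\ge1$; constants may now depend on $N$.
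Choose $\vartheta_0,\dots,\vartheta_N\in C_c^\infty(I;[0,1])$, with $\vartheta_0\not\equiv0$ and
$\vartheta_{l+1}=1$ on the support of $\vartheta_l$. Set
$$d_l:=2^{l-N}d,\qquad \cN_l:=\int_0^T\!\!\int_\T e^{-2\Phi}\,\vartheta_l^2\,W^*(d_l)^2 .$$
For $l<N$, the function $\vartheta_lW$ solves \eqref{nf} on $\T\times[-2d_l,2d_l]$, with a source
bounded by $C(\vartheta_l+|\vartheta_l'|Y^2)W^*$. We apply Proposition \ref{inner} and
Lemma \ref{interp} with width $d_l$.

Consider the last integral in $\cR$. Its weight is $O(1/\lambda)$ for $|Y|\ge d_l$, and it is
$O(1/\lambda)$ everywhere after multiplication by $Y^4$. So this integral is
$O(T\lambda^{-1/2}\cN_l+\lambda^{-1}\cN_{l+1})$. We obtain
$$T\|\vartheta_lg\|_{H^{1/8}}^2+\lambda^{-1/2}\cN_l
\lesssim\lambda^{1/2}\|g\|^2+e^{-3\lambda T}+T\lambda^{-1/2}\cN_l+\lambda^{-1}\cN_{l+1}.$$
Fix $T$ so small that the third term on the right is absorbed for every $l<N$. Since
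$\cN_N\le C$, a descending induction gives $\cN_l\le C(\lambda\|g\|^2+\lambda^{-(N-l)/2})$.
The inequality for $l=0$ then yields
\begin{equation}\label{keyloc}
\|\vartheta_0g\|_{H^{1/8}}^2\le C_N\big(\lambda^{1/2}\|g\|^2+\lambda^{-N/2}\big)
\qquad\text{for all }\lambda\ge1/T .
\end{equation}

\emph{Conclusion.} Let $O$ be an open neighbourhood of $f$ in $C^\infty(\T)$. There is an integer
$\ell\ge1$ such that $f+g_k\in O$ for all large $k$, where $g_k:=k^{-\ell}\cos kx$. Take
$N=16\ell$ and $\lambda=k^{1/4}$. The $k$-th Fourier coefficient of $\vartheta_0\cos kx$ tends to
$\hat\vartheta_0(0)/2>0$. So for $g=g_k$ the left-hand side of \eqref{keyloc} is at least
$ck^{1/4-2\ell}$, while the right-hand side is at most $Ck^{1/8-2\ell}$. For large $k$,
\eqref{keyloc} therefore fails at $g_k$, and also near $g_k$. As before, $\cA_j$ is nowhere dense.
\qed

\section{Uniqueness}

We prove Theorem \ref{th2} with $T':=T_*/2$. Take $T=T_*$ and $\eps:=\|w(0)\|_{(1)}$. On $[0,T']$
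we have $2\Phi\le\frac74\lambda T$. So \eqref{main} gives
$$\int_0^{T'}\|w\|_{(2)}^2\,dt\le C\lambda\,e^{7\lambda T/4}\big(\eps^2+e^{-3\lambda T}\big).$$
If $\eps=0$, we let $\lambda\to\infty$. Otherwise we choose $\lambda$ as in \eqref{lam}. Since
$\eps$ is bounded in terms of $M$, the right-hand side is then at most
$C\eps^{5/6}\log(2+1/\eps)\le C\eps^{2/3}$.

For the last assertion, let $t_0$ be the largest time such that $\tilde u=u$ on $[0,t_0]$. If
$t_0<T_0$, the estimate just proved, applied from time $t_0$, gives a contradiction. \qed

\section{Conclusions}

Under (H) and (H'), the Gevrey $2$ existence theory of \cite{DG} cannot be extended to any larger
Gevrey class, while uniqueness holds at finite regularity. We close with three comments.
\begin{itemize}
\item The power $1/4$ in \eqref{key} is the one dictated by Gevrey class $2$. By interpolation,
the same inequality holds for every $g$ in a bounded subset of $G^2_\tau(\T)$, and it fails there
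with any smaller power.
\item Theorem \ref{th3} needs neither (H) nor (H'), but we have proved it only for $C^\infty$
perturbations. We do not know whether it holds in every class $m>2$. Nor do we know whether
uniqueness persists when two critical curves merge.
\item Our non-existence results hold outside a meagre or countable set. For a shear flow $u_0$,
it is natural to ask whether \emph{every} $f\in\cA$ is of Gevrey class $2$. We have not proved
this.
\end{itemize}

\appendix
\section{Proof of technical lemmas}

\subsection{Proof of Lemma \ref{persist}}

We use the maximum principle, as in \cite{MW}. Recall that $L\om=0$, with
$L=\pa_t+u\pa_x+v\pa_y-\pa_y^2$. Differentiation gives
\begin{align*}
L\om_x&=-u_x\om_x-v_x\om_y,\\
L\om_y&=-\om\om_x+u_x\om_y,\\
L\om_{xx}&=-u_{xx}\om_x-2u_x\om_{xx}-v_{xx}\om_y-2v_x\om_{xy},\\
L\om_{xy}&=-\om_x^2-\om\om_{xx}+u_{xx}\om_y-v_x\om_{yy},\\
L\om_{yy}&=-2\om\om_{xy}+2u_x\om_{yy}.
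\end{align*}
Let $\theta_\alpha:=(1+y)^{\sigma+\alpha_2}\pa^\alpha\om$ and
$\Theta_j:=\sum_{|\alpha|\le j}\theta_\alpha^2$. We show successively, for $j=0,1,2$, that
$\Theta_j$ is bounded on $\{y\ge y_*\}$.

We have $|v|,|v_x|,|v_{xx}|\le My$. Since $\sigma\ge1$, the previous step bounds $(1+y)\om$ when
$j\ge1$, and also $(1+y)\om_x$ when $j=2$. The equations above therefore give
$|L\theta_\alpha|\lesssim\Theta_j^{1/2}+|\pa_y\theta_\alpha|$ for $|\alpha|\le j$. Hence
$$L\Theta_j=2\sum_{|\alpha|\le j}\big(\theta_\alpha L\theta_\alpha-(\pa_y\theta_\alpha)^2\big)
\le C\,\Theta_j .$$
The function $\Theta_j$ is bounded by some $K$ at $t=0$ and on $y=y_*$, and it is
$O((1+y)^{2\sigma+4})$. For $C'$ large, independent of $\eps>0$, the function
$e^{C't}(K+\eps(1+y)^{2\sigma+5})$ is a supersolution for $L-C$. It dominates $\Theta_j$ for large
$y$, hence everywhere by comparison. Letting $\eps\to0$ gives $\Theta_j\le Ke^{C't}$.

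These are the upper bounds in (H'). They imply
$|\om_t|=|\om_{yy}-u\om_x-v\om_y|\lesssim(1+y)^{-\sigma}$. So the lower bound persists for a short
time, with $\delta/2$. On the compact set $\{y\le y_*\}$, assumption (H) persists by the uniform
continuity of $\om$ and $\om_y$ and the implicit function theorem. The latter also gives the
stated regularity of the $a_i$. \qed

\subsection{Proof of Lemma \ref{interp}}

Here all norms are taken on $(-d,d)$. We have
$$G_Y=B/Y,\qquad (YB)_Y=YW_{YY},\qquad B_Y=W_{YY}-B/Y,\qquad B(0)=0 .$$
By the second relation, $|B/Y|$ is at most the mean of $|W_{YY}|$ between $0$ and $Y$. Hardy's
inequality gives $\|B/Y\|_{L^2}\le2\|W_{YY}\|_{L^2}$, hence $\|B_Y\|_{L^2}\le3\|W_{YY}\|_{L^2}$.
Therefore
$$\|B\|_{L^\infty}^2\le2\|B\|_{L^2}\|B_Y\|_{L^2}\lesssim\lambda^{1/2}e_\lambda[W].$$
Splitting the next integral at $|Y|=\lambda^{-1/2}$, we also find
$$\int_{-d}^d|G_Y|\lesssim\lambda^{-1/4}\|B/Y\|_{L^2}+\lambda^{1/4}\|B\|_{L^2}
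\lesssim\big(\lambda^{1/2}e_\lambda[W]\big)^{1/2}.$$
The lemma follows, since $W=W^0+YG$ and $W_Y=G+B$. \qed

\end{document}
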